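\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\Cc}{\mathcal{C}_c^\infty}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\alc}{\mathcal{A}}
\newcommand{\He}{\mathsf{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
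\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\z}{\mathfrak{z}}

\title{Distinguished $p$-adic and mod $p$ representations\\ of split reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Context}

Let $F$ be a finite extension of $\Qp$, let $G$ be the group of $F$-points of a split connected reductive group, and let $H \subset G$ be the group of $F$-points of an algebraic subgroup. A representation of $G$ is \emph{distinguished} by $H$ if it carries a non-zero $H$-invariant linear form. With complex coefficients, finding these representations is the local problem of the relative Langlands programme \cite{SV}.

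Suppose that the coefficients are $p$-adic or of characteristic $p$. Following a question of Harris, Morra \cite{Mor} showed that for $p$ odd a non-split torus distinguishes no infinite-dimensional irreducible admissible mod $p$ representation of $\GL_2(\Qp)$. Dospinescu proved a $p$-adic analogue (see the account in \cite[\S 1.1]{CW}). Chen and Wang \cite{CW} treat the maximal tori of $\GL_2(F)$ in all cohomological degrees, with $F=\Qp$ in the supersingular case. Wang and Yang \cite{WY}, together with a companion paper cited there, prove the vanishing in degree $0$ for supersingular representations of $\GL_2(F)$ and any $F$. Fan \cite{Fan} proves the vanishing of invariant multilinear forms for $\GL_2(\Qp)$.

These results rely on explicit descriptions of the representations of $\GL_2(F)$. We know of no comparable result for a simple group of higher rank, where supersingular representations have no such description.

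In this article we solve the mod $p$ problem for all $G$ and all $H$ as above, by adapting the method which Hauseux \cite{Hau} devised to compute extensions between principal series.

\subsection*{Main results}

Let $k$ be an algebraically closed field of characteristic $p$, and let $\g,\h$ be the Lie algebras of $G,H$. If $V$ is a representation of a group $R$, we write $V(R)$ for the span of the vectors $rv-v$, and $V_R=V/V(R)$. We compute coinvariants under arbitrarily small open subgroups of $H$. This determines $\Hom_H(\pi,\tau)$ for every $\tau$ with open kernel, in particular for every smooth character.

The first result (Theorem \ref{theo:ss}) says that supersingular representations are never distinguished.

\begin{theo} \label{theo:1}
Let $\pi$ be an irreducible admissible supersingular representation of $G$ over $k$. If $\h$ is not contained in the centre of $\g$, then $\pi_{H_0}=0$ for every open subgroup $H_0$ of $H$.
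\end{theo}

For example, a supersingular representation of $\GL_n(F)$, $n \geq 2$, has no irreducible admissible quotient under $\GL_{n-1}(F)$ (Corollary \ref{coro:levi}).

By \cite{AHHV}, any irreducible admissible representation has the form
\[
I(P,\sigma,Q)=\Ind_Q^G e_Q(\sigma) \Big/ \sum_{Q \subsetneq Q' \subset P(\sigma)} \Ind_{Q'}^G e_{Q'}(\sigma),
\]
where $\sigma$ is a supersingular representation of the Levi subgroup $M$ of $P$ and $e_Q(\sigma)$ is its extension to $Q$ (see Subsection \ref{sec:irr}). Let $\kk_Q \subset \q$ be the sum of the centre of $\m$ and of the root spaces of $\q$ which are not in $\m$. Put
\[
\Omega_Q=\{g \in G \mid \Ad(g)\h \subset \kk_Q\},
\]
and let $\Gamma_Q$ be the space of locally constant functions $f:\Omega_Q \to \sigma$ such that $f(qg)=e_Q(\sigma)(q)f(g)$ for $q \in Q$. The second result (Theorem \ref{theo:irr}) is a fixed point formula.

\begin{theo} \label{theo:2}
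For every sufficiently small open subgroup $H_0$ of $H$, restriction of functions induces an isomorphism
\[
I(P,\sigma,Q)_{H_0} \cong \Gamma_Q \Big/ \sum_{Q \subsetneq Q' \subset P(\sigma)} \Gamma_{Q'}|_{\Omega_Q}.
\]
\end{theo}

In particular, a spherical subgroup distinguishes only subquotients of principal series, and does so with finite multiplicity (Corollary \ref{coro:sph}).

Suppose now that $\h$ lies in no proper parabolic subalgebra of $\g$ defined over $F$. This covers the symplectic subgroups of $\GL_n(F)$, its orthogonal subgroups for $n \geq 3$, its elliptic tori, the subgroups $\GL_m(F')$ with $m[F':F]=n$, and the diagonal in any power of a group. Let $G' \subset G$ be the subgroup generated by the root subgroups. The third result (Theorem \ref{theo:adm}) needs no irreducibility and also holds in characteristic $0$.

\begin{theo} \label{theo:3}
Under this assumption on $\h$, let $H_0$ be an open subgroup of $H$.
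\begin{enumerate}[(i)]
\item Every $H_0$-invariant linear form on an admissible representation of $G$ over $k$ is $G'$-invariant.
\item Every continuous $H_0$-equivariant map from an admissible unitary Banach representation of $G$ to a finite-dimensional continuous representation of $H_0$ is $G'$-invariant.
\end{enumerate}
\end{theo}

We do not treat non-split groups, subgroups defined only over a subfield of $F$ (such as Galois pairs), or higher $\mathrm{Ext}$ groups. Unlike \cite{WY}, we assume admissibility.

\subsection*{Methods}

In \cite{Hau}, an induced representation is filtered by the orbits of a Borel subgroup $B$. Each graded piece is a space of compactly supported functions on a unipotent group. On such a piece the Hecke action of a contracting element is explicit: either it is invertible, or it is killed by an index divisible by $p$. A supersingular representation has no Bruhat filtration. Our main point is that \emph{an invariant linear form would realise it as a space of compactly supported sections on a $B$-orbit}. The computations of \cite{Hau} then apply, and they give a contradiction.

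In Section \ref{sec:2} we filter by orbits and show that infinite orbits have no coinvariants. In Section \ref{sec:3} we study the Hecke action when all proper ordinary parts vanish, and deduce that $B$ controls such a representation. The arguments there extend those of Pa\v{s}k\=unas \cite{Pas} for $\GL_2(F)$. In Section \ref{sec:4} we degenerate the stabiliser of a hypothetical linear form and prove Theorem \ref{theo:1}. Moving an invariant form to infinity is a familiar device with complex coefficients \cite{KT,SV}. In Section \ref{sec:5} we prove Theorems \ref{theo:2} and \ref{theo:3}, the Banach case by reduction modulo powers of $p$.

\subsection*{Notation and conventions}

We write $\OF$ for the ring of integers of $F$, $\varpi$ for a uniformiser and $\val$ for the valuation with $\val(\varpi)=1$. Algebraic groups are in boldface and their Lie algebras over $F$ in gothic type. We fix a split model of $\mathbf{G}$ over $\OF$ and opposite Borel subgroups $B=TN$, $B^-=TN^-$. We write $\Phi \supset \Phi^+ \supset \Delta$ for the roots, positive roots and simple roots, $U_\alpha$ for the root subgroups and $W$ for the Weyl group. A \emph{highest root} is the highest root $\gamma$ of an irreducible component of $\Phi$. The subgroup $U_\gamma$ is normal in $B$, and its normal closure in $G$ contains every root subgroup of that component.

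Put $T_0=\mathbf{T}(\OF)$, $N_0=\mathbf{N}(\OF)$ and $T^+=\{t \in T \mid \val\alpha(t) \geq 0 \text{ for all } \alpha \in \Delta\}$. An element of $T^+$ is \emph{strictly dominant} if all these inequalities are strict. Let $I$ be the pro-$p$ Iwahori subgroup of $\mathbf{G}(\OF)$ containing $N_0$.

The letter $A$ denotes a local artinian ring with maximal ideal $\m_A$ and residue field $k$. Representations are smooth and over $k$ unless otherwise stated. A non-zero admissible representation has an irreducible subrepresentation. Since $F$ has characteristic $0$, quotients of admissible representations are admissible \cite{Hen}, and the same follows over $A$ by d\'evissage. An irreducible admissible representation is supersingular if and only if it is supercuspidal, that is, not a subquotient of a representation induced from an irreducible admissible representation of a proper Levi subgroup \cite{AHHV}.

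The set $\g_\flat \subset \g$ on which we use the exponential, and the pro-$p$ groups $L_X=\exp(\OF X)$ for $X \in \g_\flat$, are described in Appendix \ref{app:exp}.

\numberwithin{theo}{subsection}

\section{Orbits and coinvariants} \label{sec:2}

We establish two properties of coinvariants. For a space of sections, they only depend on the finite orbits. The vanishing of a given vector in them is an open condition on the subgroup.

\subsection{Filtration by orbits}

\subsubsection*{Sheaves}

Let $\Y$ be a locally profinite space. As in \cite[\S 1]{BZ}, a \emph{sheaf} on $\Y$ is a module $V$ over the algebra $\Cc(\Y)$ of locally constant compactly supported $k$-valued functions, such that $\Cc(\Y)V=V$. For $\mathcal{Z} \subset \Y$ closed, $V'=\Cc(\Y-\mathcal{Z})V$ is a sheaf on $\Y-\mathcal{Z}$, and $V|_{\mathcal{Z}}=V/V'$ is a sheaf on $\mathcal{Z}$. The stalk at $y$ is $V_y=V|_{\{y\}}$. A sheaf whose stalks all vanish is zero.

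If a group acts continuously on $\Y$, we call $V$ \emph{equivariant} when it is given a compatible smooth action. For a parabolic subgroup $Q$, the representation $\Ind_Q^G\tau$ is a $G$-equivariant sheaf on $Q\backslash G$. Its stalk at $Qg$ is $\tau$, with $g^{-1}Qg$ acting by conjugation. Its restriction to a closed subset is given by restriction of functions.

\subsubsection*{Vanishing on infinite orbits}

\begin{lemm} \label{lemm:orb}
Let $L$ be a pro-$p$ group acting on $\Y$ and let $V$ be an equivariant sheaf. Suppose that $(V_y)_{L_y}=0$ for every $y$ with finite orbit, where $L_y$ is the stabiliser of $y$. Then $V_L=0$.
\end{lemm}

\begin{proof}
The algebra $\Cc(\Y/L)$ acts on $V_L$ and makes it a sheaf on $\Y/L$. Let $O$ be an orbit. Every compact subset of $\Y-O$ lies in an $L$-stable compact open subset of $\Y-O$, so the stalk of $V_L$ at $O$ is $(V|_O)_L$. If $O=Ly$ is finite, this is $(V_y)_{L_y}=0$.

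Suppose that $O$ is infinite. Let $v \in V|_O$ be fixed by an open normal subgroup $L'$ of $L$. To show that $v$ vanishes in the coinvariants, we may assume that it is supported on one $L'$-orbit $O'$, which is infinite. Choose an open normal subgroup $L''$ of $L'$ which is not transitive on $O'$. Its orbits $O_1,\dots,O_r$ in $O'$ are permuted transitively by $L'$, so $p$ divides $r$. The vectors $1_{O_i}v$ are $L'$-translates of each other and their sum is $v$. Hence $v$ has the same image in the coinvariants as $r\,1_{O_1}v=0$.
\end{proof}

This is the index computation behind the nilpotence statements of \cite[\S 3.3]{Hau}.

\begin{coro} \label{coro:ind}
Let $Q$ be a parabolic subgroup and $\tau$ a representation of $Q$. If no $G$-conjugate of $\h$ lies in $\q$, then $(\Ind_Q^G\tau)_{H_0}=0$ for every open subgroup $H_0$ of $H$.
\end{coro}

\begin{proof}
We may assume that $H_0$ is pro-$p$. If $Qg$ has a finite orbit, then its stabiliser is open in $H$, so $\Ad(g)\h \subset \q$. Thus all orbits are infinite.
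\end{proof}

\subsection{Limits of subgroups}

\begin{lemm} \label{lemm:lim}
Let $V$ be a smooth representation of $G$ over $A$. Let $R$ and $(R_i)_{i \geq 0}$ be subgroups of $G$ such that every element of $R$ is the limit of a sequence $r_i \in R_i$. If $v \in V(R)$, then $v \in V(R_i)$ for all large $i$. The hypothesis holds in the following cases.
\begin{enumerate}[(i)]
\item $R_i=\exp\rr_i$ and $R=\exp\rr$, where the subalgebras $\rr_i \subset \n$ converge to $\rr$ in a Grassmannian.
\item $R_i=L_{Y_i}$ and $R=\exp(FY)$, where $Y_i \in \g_\flat$, $c_i \to 0$ in $F$ and $c_iY_i \to Y$. In this case $Y$ is nilpotent.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $v=\sum_j (r^{(j)}-1)v_j$ with $r^{(j)} \in R$. By smoothness the sum does not change when each $r^{(j)}$ is replaced by a close enough element. Case (i) is clear. In case (ii) the eigenvalues of $c_iY_i$ tend to $0$, so $Y$ is nilpotent. For $a \in F$ we have $ac_i \in \OF$ for large $i$, and $\exp(ac_iY_i) \to \exp(aY)$.
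\end{proof}

\section{Hecke action and the Borel subgroup} \label{sec:3}

We show that long Hecke operators vanish on an admissible representation without proper ordinary parts. We then follow galleries into the dominant chamber in order to recover the action of $G$ from that of $B$.

\subsection{Definition and nilpotence}

\subsubsection*{Hecke operators}

Let $\Nor$ be the normaliser of $T$ in $G$, so that $G=B\Nor I$. It acts on the apartment of $T$, an element $t \in T$ acting by the translation $\nu(t)$ with $\alpha(\nu(t))=-\val\alpha(t)$. To an affine root $a=\alpha+r$, of gradient $\alpha$, corresponds a compact open subgroup $U_a \subset U_\alpha$, and $xU_ax^{-1}=U_{xa}$ for $x \in \Nor$.

Let $\alc$ be the alcove on which $0<\alpha<1$ for all $\alpha \in \Phi^+$. Then $U_a \subset I$ if and only if $a$ is positive on $\alc$. The length $\ell(x)$ is the number of walls separating $\alc$ and $x\alc$. We call $x$ \emph{dominant} if $x\alc$ lies in the dominant Weyl chamber.

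For a representation $V$ and $x \in \Nor$, define an operator on $V^I$ by
\[
\He_xv=\sum_{g \in IxI/I} gv.
\]
For a simple affine root $a$ of gradient $\alpha$, take the homomorphism $\mathrm{SL}_2(F) \to G$ which sends the upper and lower unipotent matrices with entry $c \in \OF$ to elements $u_a(c) \in U_a$ and $u_{-a}(c) \in U_{-a}$. Let $n_a$ be the image of $\left(\begin{smallmatrix} 0&1\\-1&0 \end{smallmatrix}\right)$ and put $\He_a=\He_{n_a}$. By \cite[Theorem 1]{Vig05} we have, for $v \in V^I$,
\begin{equation} \label{rel}
\He_x\He_y=\He_{xy} \ \text{ if } \ell(xy)=\ell(x)+\ell(y), \qquad \He_a\He_av \in k[T_0]\,\He_av.
\end{equation}
The identity
$\left(\begin{smallmatrix} 1&c\\0&1 \end{smallmatrix}\right)
\left(\begin{smallmatrix} 0&1\\-1&0 \end{smallmatrix}\right)
=\left(\begin{smallmatrix} 1&0\\c^{-1}&1 \end{smallmatrix}\right)
\left(\begin{smallmatrix} -c&1\\0&-c^{-1} \end{smallmatrix}\right)$
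gives
\begin{equation} \label{Ta}
\He_av=\sum_c u_a(c)n_av=n_av+\sum_{c \neq 0} u_{-a}(c^{-1})\,\alpha^\vee(-c)\,v,
\end{equation}
where $c$ runs over the Teichm\"uller representatives of the residue field of $F$.

\subsubsection*{Ordinary parts}

Let $P=MN_P$ be a parabolic subgroup with $T \subset M$, and put $N_{P,0}=I \cap N_P$. Let $Z_M$ be the centre of $M$ and $Z_M^+$ the monoid of those $z \in Z_M$ with $zN_{P,0}z^{-1} \subset N_{P,0}$. It has a Hecke action on $V^{N_{P,0}}$. By the Iwahori decomposition, this action preserves $V^I$ and is given there by
\begin{equation} \label{Tz}
\He_zv=\sum_{n \in N_{P,0}/zN_{P,0}z^{-1}} nzv.
\end{equation}
Emerton's functor $\Ord_PV$ is the locally $Z_M$-finite part of $\Hom_{k[Z_M^+]}(k[Z_M],V^{N_{P,0}})$. If $V$ is admissible, then $\Ord_PV$ is an admissible representation of $M$, and
\begin{equation} \label{adj}
\Hom_G(\Ind_{P^-}^G\sigma,V) \cong \Hom_M(\sigma,\Ord_PV)
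\end{equation}
for every admissible $\sigma$ (see \cite[Theorems 3.3.3 and 4.4.6]{Em} for finite coefficient fields and \cite{Vig16} in general).

We say that $V$ \emph{has no ordinary parts} if it is admissible and $\Ord_PV=0$ for all $P \neq G$. By \eqref{adj}, this holds for a supersingular irreducible admissible representation.

\begin{lemm} \label{lemm:nil}
Suppose that $V$ has no ordinary parts.
\begin{enumerate}[(i)]
\item If $z=\mu(\varpi)$ with $\mu$ a non-central cocharacter of $\mathbf{T}$, then $\He_z$ is nilpotent on $V^I$.
\item The operator $\He_x$ is zero on $V^I$ when $\ell(x)$ is large enough.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $M$ be the centraliser of $\mu$ and let $P=MN_P$ be the parabolic subgroup whose radical is contracted by $z$. The summand of the finite-dimensional space $V^I$ on which $\He_z$ is invertible is stable under $Z_M^+$. The monoid $Z_M$ is generated by $Z_M^+$ and $z^{-1}$, so the action on this summand extends to $Z_M$. The summand therefore embeds in $\Ord_PV=0$. This proves (i).

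For $\alpha \in \Delta$, choose a cocharacter $\mu_\alpha$ orthogonal to $\Delta-\{\alpha\}$ with $c_\alpha=\langle\alpha,\mu_\alpha\rangle>0$, and put $z_\alpha=\mu_\alpha(\varpi^{-1})$. Choose $m$ such that $\He_{z_\alpha}^m=0$ on $V^I$ for all $\alpha$. Write $x=ny$ with $n \in \Nor \cap \mathbf{G}(\OF)$ and $y$ dominant, so that $\ell(x)=\ell(n)+\ell(y)$. For $\xi \in y\alc$ we have
\[
\ell(y)=\sum_{\beta \in \Phi^+} \lfloor\beta(\xi)\rfloor.
\]
If $\ell(x)$ is large, then $\alpha(\xi)>mc_\alpha$ for some $\alpha \in \Delta$. The element $y'=z_\alpha^{-m}y$ is then dominant, and the formula gives $\ell(y)=m\ell(z_\alpha)+\ell(y')$. Hence $\He_x=\He_n\He_{z_\alpha}^m\He_{y'}=0$.
\end{proof}

\subsection{Galleries into the dominant chamber}

\subsubsection*{Forward steps}

Let $x \in \Nor$ have image $w \in W$, and let $a$ be a simple affine root of gradient $\alpha$. We call the step from $x$ to $xn_a$ \emph{forward} if $w(\alpha) \notin \Phi^+$. We then also write $w \to ws_\alpha$. In that case the group $U=xU_{-a}x^{-1}=(xn_a)U_a(xn_a)^{-1}$ lies in $N$. The two expressions in \eqref{Ta} give, for $v \in V^I$,
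\begin{align}
xn_a\He_av &\in k[U]\,x\,k[T_0]v, \label{fw1} \\
xn_av-x\He_av &\in k[U]\,x\,k[T_0]v. \label{fw2}
\end{align}

\begin{lemm} \label{lemm:gal}
\begin{enumerate}[(i)]
\item Let $x$ be dominant. Write $x=n_{a_1}\cdots n_{a_l}\omega$ with $l=\ell(x)$ and $\ell(\omega)=0$, and put $x_i=n_{a_1}\cdots n_{a_i}$. Every step from $x_{i-1}$ to $x_i$ is forward, and its group $U$ lies in $N \cap xIx^{-1}$.
\item Any element of $W$ can be reached from any other by a sequence of arrows.
\end{enumerate}
\end{lemm}

\begin{proof}
The affine root $b=x_{i-1}a_i$ is positive on $\alc$ and negative on $x\alc$. If its gradient were positive, it would be positive on the whole dominant chamber. So the step is forward, and $U=U_{-b} \subset xIx^{-1}$. This proves (i).

If $w \neq 1$, some $\alpha \in \Delta$ has $w(\alpha) \notin \Phi^+$, and the arrow $w \to ws_\alpha$ lowers the length in $W$. So $w$ leads to $1$. Conversely, after a translation by the coroot lattice, $w$ is the image of a dominant product of elements $n_a$. By (i), $1$ leads to $w$.
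\end{proof}

\subsubsection*{Generation and subrepresentations}

\begin{prop} \label{prop:gen}
For any representation $V$ of $G$ we have $k[G]V^I=k[B]V^I$, and $V^I \subset k[N_0]\,zV^I$ for all $z \in T^+$.
\end{prop}

\begin{proof}
Let $x$ be dominant. The space $V^I$ is stable under $T_0$, the $\He_a$ and the elements of length $0$. By \eqref{fw2}, Lemma \ref{lemm:gal} (i) and induction on $i$, we get
\[
xV^I \subset k[N \cap xIx^{-1}]\,V^I.
\]
Every element of $\Nor$ becomes dominant after left multiplication by an element of $T$. Together with $G=B\Nor I$, this gives the first assertion. For the second, take $x=z^{-1}$ and multiply by $z$.
\end{proof}

The next lemma is the first step of \cite[Proposition 4.2]{Pas}.

\begin{lemm} \label{lemm:fix}
Let $V$ be a representation of $G$. A non-zero subspace $V' \subset V$ which is stable under $I \cap B$ and $T^+$ meets $V^I$ non-trivially.
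\end{lemm}

\begin{proof}
Let $v \in V'$ be non-zero and let $z$ be strictly dominant. For large $m$, the vector $z^mv$ is fixed by $I \cap N^-$. Then $k[I]z^mv=k[I \cap B]z^mv \subset V'$ is a non-zero representation of the pro-$p$ group $I$, so it has a non-zero fixed vector.
\end{proof}

\begin{prop} \label{prop:B}
If $V$ has no ordinary parts, then every non-zero $B$-stable subspace $V' \subset V$ contains a non-zero $G$-stable subspace.
\end{prop}

\begin{proof}
For $w \in W$ with lift $x \in \Nor$, put $V_w=\{v \in V^I \mid xv \in V'\}$. This space does not depend on the lift and is stable under $T_0$. Consider an arrow $w \to w'$ given by $a$. By \eqref{fw1} and \eqref{fw2}:
\begin{enumerate}[(a)]
\item $\He_aV_w \subset V_{w'}$;
\item if $v$ and $\He_av$ both lie in $V_w$, then $v \in V_{w'}$.
\end{enumerate}

By Lemma \ref{lemm:fix} there is a non-zero $v_0 \in V_1$. Consider the $y \in \Nor$ such that $\He_yv_0$ is a non-zero element of some $V_w$. The element $y=1$ is one of them. By Lemma \ref{lemm:nil} (ii) we can choose one of maximal length. Put $v=\He_yv_0$.

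Suppose that $v \in V_w$, and let $w \to w'$ be an arrow given by $a$. If $\ell(n_ay)>\ell(y)$, then $\He_av=\He_{n_ay}v_0$ lies in $V_{w'}$ by (a), so it is zero by maximality. Otherwise $v \in \He_aV^I$, so $\He_av \in k[T_0]v$ by \eqref{rel}. In both cases $\He_av \in V_w$, and (b) gives $v \in V_{w'}$.

By Lemma \ref{lemm:gal} (ii), $v$ lies in every $V_w$. Since $G=B\Nor I$, we conclude that $k[G]v \subset V'$.
\end{proof}

\subsubsection*{Conclusion}

Let $\pi$ be irreducible, admissible and supersingular. Then
\begin{equation} \label{concl}
\pi=k[B]\pi^I, \qquad \pi^I \subset k[N_0]\,z\pi^I \ \text{ for all } z \in T^+,
\end{equation}
and every proper $B$-stable subspace of $\pi$ is zero.

\section{Coinvariants of a supersingular representation} \label{sec:4}

Let $\pi$ be an irreducible admissible supersingular representation of $G$. We first show that it has no coinvariants under a unipotent subgroup. We then reduce the general case to a split semisimple element, where the Hecke action gives a contradiction.

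\subsection{Unipotent subgroups}

\begin{prop} \label{prop:uni}
If $Y \in \g$ is nilpotent and non-zero, then $\pi_{\exp(FY)}=0$.
\end{prop}

For an $F$-subalgebra $\rr \subset \n$ we write $R=\exp\rr$. Let $e$ be the largest dimension of such a subalgebra with $\pi_R \neq 0$. Every nilpotent element is $G$-conjugate to an element of $\n$, so we have to show that $e=0$. In the rest of this subsection we suppose that $e \geq 1$.

\subsubsection*{Choice of an orbit}

The subalgebras of $\n$ of dimension $e$ are the $F$-points of a projective variety on which $\mathbf{B}$ acts. For $v \in \pi$, let $S(v)$ be the set of those $\rr$ for which $v \notin \pi(R)$. It is compact by Lemma \ref{lemm:lim} (i). We have $S(bv)=bS(v)$ for $b \in B$, and $S(v+v') \subset S(v) \cup S(v')$.

Put $S=\bigcup_{v \in \pi^I} S(v)$. This set is compact because $\pi^I$ has finite dimension. By \eqref{concl} it is non-empty, and
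\begin{equation} \label{walk}
\text{for } \rr \in S \text{ and } z \in T^+ \text{ there is } n \in N_0 \text{ with } (nz)^{-1}\rr \in S.
\end{equation}

\begin{lemm} \label{lemm:cell}
There is a $T$-stable subalgebra $\rr_0 \subset \n$ of dimension $e$, with $\pi_{R_0} \neq 0$, such that $S$ meets the orbit $\Y=N\rr_0$ in a compact set.
\end{lemm}

\begin{proof}
Choose $\rr_1 \in S$ whose orbit $\mathbf{O}$ under $\mathbf{B}$ has minimal dimension. The boundary of $\mathbf{O}$ consists of orbits of smaller dimension, so it does not meet $S$. Hence $S \cap \mathbf{O}(F)$ is compact.

Let $\mathbf{B}_1$ be the stabiliser of $\rr_1$. Suppose that it does not surject onto $\mathbf{T}$. Then some non-trivial character $\chi$ of $\mathbf{B}$ is trivial on $\mathbf{B}_1$, and $b\rr_1 \mapsto \chi(b)$ is an invertible regular function on $\mathbf{O}$. Its valuation is bounded on $S \cap \mathbf{O}(F)$. By \eqref{walk}, this function takes on that set the value $\chi(z)^{-1}$ for every $z \in T^+$. This is impossible, since $T^+$ generates the group $T$.

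Thus $\mathbf{B}_1$ contains a maximal torus of $\mathbf{B}$ defined over $F$. Such a torus is $N$-conjugate to $\mathbf{T}$, so $N\rr_1$ contains a $T$-stable point $\rr_0$. Then $\mathbf{O}$ is a homogeneous space under $\mathbf{N}$ with unipotent stabiliser, and therefore $\mathbf{O}(F)=N\rr_0$.
\end{proof}

The space $\Y$ is $B$-stable, and it is homeomorphic to the quotient of $N$ by the stabiliser of $\rr_0$. So the powers of a strictly dominant element shrink every compact subset of $\Y$ to the point $\rr_0$. Thus $\Y$ plays the role of a Bruhat cell.

\subsubsection*{The representation as a sheaf}

For $v \in \pi$ put $\supp(v)=S(v) \cap \Y$. This set is closed in $\Y$. Since $\pi=k[B]\pi^I$, it lies in finitely many $B$-translates of $S \cap \Y$, so it is compact. The vectors with empty support form a $B$-stable subspace, which is proper because $\pi_{R_0} \neq 0$. Hence only $0$ has empty support.

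\begin{lemm} \label{lemm:sheaf}
The representation $\pi$ is a $B$-equivariant sheaf on $\Y$, whose stalk at $\rr$ is $\pi_R$.
\end{lemm}

\begin{proof}
Let $v \in \pi$ and let $\U \subset \Y$ be compact and open. We claim that there is a unique $v_\U \in \pi$ with
\[
\supp(v_\U) \subset \U \quad \text{and} \quad \supp(v-v_\U) \subset \Y-\U.
\]
The difference of two such vectors has empty support, which gives uniqueness.

For existence, choose $b_1,\dots,b_r \in B$ with $v \in \sum_j b_j\pi^I$. Put $C=\bigcup_j b_jN_0$ and let $z$ be strictly dominant. By \eqref{concl}, for every $m$ the vector $v$ is a sum of vectors $bz^mv'$ with $b \in C$ and $v' \in \pi^I$. The support of such a term lies in $bz^m(S \cap \Y)$. The set $C$ is compact and $z^m(S \cap \Y)$ shrinks to $\rr_0$. So for large $m$ each of these supports lies either in $\U$ or in its complement. We take for $v_\U$ the sum of the terms of the first kind.

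By uniqueness, $v_\U$ is linear in $v$ and additive for disjoint unions in $\U$. For the same reason $(v_\U)_{\U'}=v_{\U \cap \U'}$ and $b(v_\U)=(bv)_{b\U}$ for $b \in B$, and $v_\U=v$ if $\U \supset \supp(v)$. So the rule $1_\U v=v_\U$ defines an equivariant sheaf. Finally, $v_\U=0$ if and only if $\U$ misses $\supp(v)$. As supports are closed, the germ of $v$ at $\rr$ vanishes exactly when $v \in \pi(R)$.
\end{proof}

\subsubsection*{Computation for root subgroups}

Put $\Psi=\{\alpha \in \Phi \mid \pi_{U_\alpha} \neq 0\}$. This set is stable under $W$.

\begin{lemm} \label{lemm:Psi}
The set of roots of $\rr_0$ is $\Psi \cap \Phi^+$.
\end{lemm}

\begin{proof}
If $\g_\alpha \subset \rr_0$, then $\pi_{U_\alpha}$ surjects onto $\pi_{R_0} \neq 0$.

Conversely, let $\alpha \in \Psi \cap \Phi^+$, and let $\mathcal{Z} \subset \Y$ be the closed set of points fixed by $U_\alpha$. The action is algebraic, so the orbits of $U_\alpha \cap N_0$ on $\Y-\mathcal{Z}$ are infinite. By Lemma \ref{lemm:orb} we get $\pi_{U_\alpha}=(\pi|_{\mathcal{Z}})_{U_\alpha}$. Since $U_\alpha$ acts trivially on $\mathcal{Z}$, the right-hand side is a sheaf on $\mathcal{Z}$ with stalks $(\pi_R)_{U_\alpha}$.

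One of these stalks is non-zero. So there is $\rr \in \Y$, normalised by $U_\alpha$, with $\pi_{RU_\alpha} \neq 0$. The maximality of $e$, applied to the subalgebra $\rr+\g_\alpha$, gives $\g_\alpha \subset \rr$. Write $\rr=\Ad(n)\rr_0$ with $n \in N$, and let $X_\alpha$ span $\g_\alpha$. Then $\rr_0$ contains $\Ad(n^{-1})X_\alpha$, whose component in $\g_\alpha$ is $X_\alpha$. As $\rr_0$ is $T$-stable, it contains $X_\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uni}]
By Lemma \ref{lemm:Psi}, the set $\Psi \cap \Phi^+$ is non-empty, and it contains every root which is a sum of two of its elements. Take an irreducible component of $\Phi$ meeting $\Psi$, with highest root $\gamma$. We claim that $\gamma \in \Psi$.

By $W$-stability it suffices to find in $\Psi$ a root of this component with the same length as $\gamma$. If there is none, then $\Psi$ contains all the short roots of the component. The highest short root $\beta$ differs from $\gamma$, so $\beta+\delta$ is a root for some $\delta \in \Delta$. Since $\beta$ is dominant, $|\beta+\delta|^2 \geq |\beta|^2+|\delta|^2$. Hence $\delta$ is short and $\beta+\delta$ is long. But then $\beta+\delta \in \Psi$, a contradiction. This proves the claim.

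The subspace $\pi(U_\gamma)$ is thus proper. It is $B$-stable, so it is zero. Therefore all the root subgroups of the component act trivially on $\pi$. Let $P=MN_P$ be the standard parabolic subgroup such that the roots of $M$ are those of the other components. Then $\pi|_M$ is irreducible and admissible, and $\pi$ embeds in $\Ind_P^G(\pi|_M)$. This contradicts supercuspidality. Hence $e=0$.
\end{proof}

\subsection{Arbitrary subgroups}

\begin{theo} \label{theo:ss}
If $X \in \g_\flat$ is not central, then $\pi_{L_X}=0$. Consequently, if $\h$ is not contained in the centre of $\g$, then $\pi_{H_0}=0$ for every open subgroup $H_0$ of $H$.
\end{theo}

The second assertion follows from the first, because $H_0$ contains $L_X$ for every small enough $X \in \h$. We suppose that $\pi_{L_X} \neq 0$, and we put
\[
S=\{Y \in \Ad(G)X \mid \pi^I \not\subset \pi(L_Y)\}.
\]
By \eqref{concl}, the set $S$ meets every $B$-orbit in $\Ad(G)X$, and it satisfies \eqref{walk} for the adjoint action.

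\subsubsection*{Reduction to the split torus}

\begin{lemm} \label{lemm:bdd}
The set $S$ is bounded in $\g$, and $X$ is $G$-conjugate to an element of $\ttt$.
\end{lemm}

\begin{proof}
Suppose that $Y_i \in S$ tends to infinity. After passing to a subsequence, there are $c_i \to 0$ such that $c_iY_i$ has a limit $Y \neq 0$. Then $Y$ is nilpotent, and $\pi^I \subset \pi(\exp FY)$ by Proposition \ref{prop:uni}. Apply Lemma \ref{lemm:lim} (ii) to a basis of $\pi^I$. We get $\pi^I \subset \pi(L_{Y_i})$ for large $i$, a contradiction. So $S$ is bounded.

Let $Y \in S$ and let $z$ be strictly dominant. By \eqref{walk} there are $n_m \in N_0$ such that $\Ad(z^{-m})\Ad(n_m^{-1})Y$ is bounded. Since $\Ad(z^{-1})$ expands $\n$, the component of $\Ad(n_m^{-1})Y$ in $\n$ tends to $0$. A limit point $n$ of the $n_m$ therefore satisfies $\Ad(n^{-1})Y \in \bb^-$.

It follows that $\Ad(G)X$ meets $\bb^-$, hence also $\bb$. As $S$ meets every $B$-orbit, we can repeat the argument with $Y \in S \cap \bb$. Then $\Ad(n^{-1})Y \in \bb \cap \bb^-=\ttt$.
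\end{proof}

\subsubsection*{Hecke action on the orbit}

\begin{proof}[Proof of Theorem \ref{theo:ss}]
By Lemma \ref{lemm:bdd} we may assume that $X \in \ttt$. After conjugating by $\Nor$, we may also assume that the centraliser of $X$ is the Levi subgroup $M$ of a standard parabolic subgroup $P=MN_P$. We have $P \neq G$. The map $n \mapsto \Ad(n)X$ is a homeomorphism from $N_P$ onto the orbit $\Ad(B)X=X+\n_P$. For $v \in \pi$ put
\[
\supp(v)=\{Y \in X+\n_P \mid v \notin \pi(L_Y)\}.
\]
This set is bounded, by Lemma \ref{lemm:bdd} and the equality $\pi=k[B]\pi^I$. The vectors with empty support form a proper $B$-stable subspace, so only $0$ has empty support.

Let $V'$ be the space of vectors with support in $\Ad(N_{P,0})X$. It is stable under $I \cap B$ and $T^+$. It is non-zero, because a large power of a strictly dominant element moves any vector into it. By Lemma \ref{lemm:fix} it contains a non-zero $v \in \pi^I$.

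Take $z=\mu(\varpi) \in T^+$, where $\mu$ is a cocharacter with centraliser $M$. By \eqref{Tz},
\[
\He_z^mv=\sum_{n \in N_{P,0}/z^mN_{P,0}z^{-m}} nz^mv.
\]
The term $nz^mv$ has non-empty support contained in $\Ad(nz^mN_{P,0}z^{-m})X$, and these sets are pairwise disjoint. So $\He_z^mv \neq 0$ for all $m$. This contradicts Lemma \ref{lemm:nil} (i).
\end{proof}

\section{Application to distinction} \label{sec:5}

We compute the coinvariants of all irreducible admissible representations. We then treat arbitrary admissible representations, and unitary Banach representations, when $H$ is far from every parabolic subgroup.

\subsection{Irreducible representations} \label{sec:irr}

\subsubsection*{The classification}

We recall the results of \cite[Theorems 1--5 and \S II.7]{AHHV}. Let $P=MN_P$ be a standard parabolic subgroup and $\sigma$ an irreducible admissible supersingular representation of $M$, inflated to $P$. There is a largest parabolic subgroup $P(\sigma) \supset P$ to which $\sigma$ extends. For $P \subset Q \subset P(\sigma)$, the extension $e_Q(\sigma)$ to $Q$ is unique, and it is trivial on the root subgroups of $Q$ which are not in $M$. The simple roots of the Levi subgroup of $P(\sigma)$ which are not roots of $M$ are orthogonal to those of $M$. The representation $I(P,\sigma,Q)$ of the introduction is irreducible and admissible, and every irreducible admissible representation is of this form.

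By the orthogonality, $\kk_Q$ is a $Q$-stable ideal of $\q$ and $\q=[\m,\m] \oplus \kk_Q$. For $Q \subset Q'$ we have $\kk_Q \subset \kk_{Q'}$, so $\Omega_Q \subset \Omega_{Q'}$. For $\pi=I(P,\sigma,Q)$ we put
\[
J_\h(\pi)=\Gamma_Q \Big/ \sum_{Q \subsetneq Q' \subset P(\sigma)} \Gamma_{Q'}|_{\Omega_Q}.
\]
The normaliser of $\h$ in $G$ acts on this space by right translation.

\subsubsection*{The fixed point formula}

\begin{theo} \label{theo:irr}
For every sufficiently small open subgroup $H_0$ of $H$, restriction to $\Omega_Q$ induces an isomorphism $\pi_{H_0} \cong J_\h(\pi)$.
\end{theo}

\begin{proof}
The set $Q\backslash\Omega_Q$ is closed in $Q\backslash G$. So we have an $H$-equivariant exact sequence
\[
0 \to V' \to \Ind_Q^G e_Q(\sigma) \to \Gamma_Q \to 0,
\]
where $V'$ is a sheaf on the complement of $Q\backslash\Omega_Q$.

The representation $\sigma$ has a smooth central character. Hence the Lie algebra of the kernel of $e_Q(\sigma)$ contains $\kk_Q$. Now $G=Q\mathbf{G}(\OF)$ and $\mathbf{G}(\OF)$ is compact. So for all small enough $X \in \h$ and all $g \in \Omega_Q \cap \mathbf{G}(\OF)$, the element $g\exp(X)g^{-1}$ lies in that kernel. It follows that a small enough open subgroup $H_0$ acts trivially on $\Gamma_Q$. We may assume that $H_0$ is pro-$p$.

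We check the hypothesis of Lemma \ref{lemm:orb} for $V'$. Let $g \notin \Omega_Q$ be such that $Qg$ has a finite $H_0$-orbit. Its stabiliser is open in $H$, so $\Ad(g)\h \subset \q$. Since $g \notin \Omega_Q$, there is an arbitrarily small $X \in \Ad(g)\h$ whose component $X'$ in $[\m,\m]$ is non-zero. For $a \in \OF$, the element $\exp(aX)$ acts on $e_Q(\sigma)$ as $\exp(aX')$ does. By Theorem \ref{theo:ss} applied to $M$, the stalk at $Qg$ has no coinvariants under the stabiliser.

Thus $V'_{H_0}=0$ and $(\Ind_Q^G e_Q(\sigma))_{H_0}=\Gamma_Q$. The image of $\Ind_{Q'}^G e_{Q'}(\sigma)$ in $\Gamma_Q$ is $\Gamma_{Q'}|_{\Omega_Q}$. The theorem follows because coinvariants are right exact.
\end{proof}

\begin{coro} \label{coro:sph}
Suppose that $J_\h(\pi) \neq 0$.
\begin{enumerate}[(i)]
\item If $\h$ lies in no proper parabolic subalgebra defined over $F$, then $\pi$ is a character.
\item If $\mathbf{H}$ is spherical, then $\pi$ is a subquotient of a principal series and $J_\h(\pi)$ has finite dimension.
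\end{enumerate}
\end{coro}

\begin{proof}
The set $\Omega_Q$ is non-empty, so we may assume that $\h \subset \kk_Q$.

In case (i) this forces $Q=G$. It also forces $M=T$, since otherwise $\kk_G$ would lie in a proper parabolic subalgebra. So $\pi=e_G(\sigma)$ is a character.

In case (ii), the equality $\h+\Ad(g)\bb^-=\g$ holds for $g$ in a dense Zariski open set, hence for some $g \in N$. As $N$ normalises $\kk_Q$, we get $\kk_Q+\bb^-=\g$. So $M$ has no positive root, that is $M=T$, and $\sigma$ is a character. The points of $Q\backslash\Omega_Q$ are fixed by the identity component of $\mathbf{H}$. They are finite in number, because a spherical subgroup has finitely many orbits on the flag variety \cite{Bri}.
\end{proof}

\begin{rema}
Take $G=\GL_n(F)$ and $H=\GL_a(F) \times \GL_b(F)$ with $a+b=n$ and $a,b \geq 1$. The only proper non-zero $\h$-stable subspaces of $F^n$ are the two blocks. So, apart from characters, only the representations attached to $M=T$ and to $Q$ of type $(a,b)$ or $(b,a)$ can contribute. If $\pi$ is induced from a character of such a $Q$, then $J_\h(\pi)$ has dimension $1$ for $a \neq b$ and $2$ for $a=b$. If $\pi$ is a twist of the generalised Steinberg representation of $Q$, the dimensions are $0$ and $1$.
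\end{rema}

\begin{coro} \label{coro:levi}
Let $G_1 \subset G$ be a reductive subgroup whose centre has Lie algebra $\z$, and let $\tau$ be an irreducible admissible representation of $G_1$. Then
\[
\Hom_{G_1}(\pi,\tau)=\Hom_{G_1}(J_\z(\pi),\tau).
\]
This space is zero if $\pi$ is supersingular and $\z$ is not central in $\g$. The latter condition holds for proper Levi subgroups, and for $\GL_{n-1}(F) \subset \GL_n(F)$ with $n \geq 2$.
\end{coro}

\begin{proof}
An open subgroup of the centre of $G_1$ acts trivially on $\tau$. Apply Theorems \ref{theo:irr} and \ref{theo:ss} with $H$ equal to this centre.
\end{proof}

\subsection{Admissible and Banach representations}

Let $E$ be a finite extension of $\Qp$, with ring of integers $\mathcal{O}_E$ and uniformiser $\varpi_E$. A unitary $E$-Banach representation $\Pi$ has a $G$-stable unit ball $\Pi^0$. If $\Pi$ is admissible, then so is the smooth representation $\Pi^0/\varpi_E^m\Pi^0$ for every $m$. When dealing with $\Pi$ we take for $k$ an algebraic closure of the residue field of $E$.

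\subsubsection*{Subgroups contained in no proper parabolic subgroup}

\begin{theo} \label{theo:adm}
Suppose that $\h$ lies in no proper parabolic subalgebra defined over $F$, and let $H_0$ be an open subgroup of $H$.
\begin{enumerate}[(i)]
\item If $V$ is an admissible representation of $G$ over $A$, then $V(G') \subset V(H_0)$.
\item Let $\Pi$ be an admissible unitary $E$-Banach representation of $G$ and $\tau$ a finite-dimensional continuous representation of $H_0$ over $E$. Every continuous $H_0$-equivariant map $\lambda:\Pi \to \tau$ is $G'$-invariant. In particular $\lambda=0$ if $\Pi$ is topologically irreducible and $G'$ acts non-trivially on it.
\end{enumerate}
\end{theo}

\begin{proof}
We prove (i). Replace $V$ by its quotient by the largest $G$-stable submodule of $V(H_0)$. Then $V(H_0)$ contains no non-zero $G$-stable submodule, and we must show that $G'$ acts trivially on $V$. Let $V_1 \subset V$ be the submodule killed by $\m_A$. It is an admissible representation over $k$.

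If $P \neq G$, the image of any map $\Ind_{P^-}^G\sigma \to V_1$ lies in $V(H_0)$ by Corollary \ref{coro:ind}, so it is zero. By \eqref{adj}, $V_1$ has no ordinary parts.

Let $\pi \subset V_1$ be irreducible. It is not contained in $V(H_0)$, so $\pi_{H_0} \neq 0$. By Theorem \ref{theo:irr} and Corollary \ref{coro:sph} (i), $\pi$ is a line $kf$. Since this line is $G$-stable, we have $f \notin V(gH_0g^{-1})$ for all $g \in G$.

Let $\gamma$ be a highest root. We claim that $f \notin V(U_\gamma)$. The algebra $\h$ has a non-zero projection to the simple factor of $\g$ containing $\g_\gamma$, as otherwise it would lie in a proper parabolic subalgebra. This factor is an irreducible representation of $G$. So there are $X \in \h \cap \g_\flat$ with $L_X \subset H_0$, and $g \in G$, such that $\Ad(g)X$ has a non-zero component $X_\gamma$ in $\g_\gamma$. Let $\mu$ be the sum of the positive coroots of this factor, and put
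\[
Y_m=\Ad(\mu(\varpi^{-m})g)X, \qquad c_m=\varpi^{m\langle\gamma,\mu\rangle}.
\]
Then $c_m \to 0$ and $c_mY_m \to X_\gamma$. Since $f \notin V(L_{Y_m})$ for all $m$, the claim follows from Lemma \ref{lemm:lim} (ii).

The $B$-stable space $V(U_\gamma) \cap V_1$ therefore contains no irreducible representation of $G$. It is zero by Proposition \ref{prop:B}. As $\m_A$ is nilpotent, $V(U_\gamma)=0$. Thus $U_\gamma$ acts trivially for every highest root $\gamma$, and so does $G'$.

We prove (ii). We may assume that $H_0$ is compact. It then stabilises a lattice $\tau^0 \subset \tau$, and we may assume that $\lambda(\Pi^0) \subset \tau^0$. For each $m$, an open subgroup of $H_0$ acts trivially on $\tau^0/\varpi_E^m\tau^0$. So $\lambda$ modulo $\varpi_E^m$ is invariant under that subgroup.

Let $A$ be the quotient by $\varpi_E^m$ of the ring of integers of the maximal unramified extension of $E$. It is faithfully flat over $\mathcal{O}_E/\varpi_E^m$. By (i) applied to $A \otimes_{\mathcal{O}_E} \Pi^0$, the map $\lambda$ is $G'$-invariant modulo $\varpi_E^m$. This holds for all $m$, so $\lambda$ is $G'$-invariant. The last assertion follows because $\Pi(G')$ is $G$-stable.
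\end{proof}

\begin{coro}
Let $V_1,\dots,V_r$ be admissible representations of $G$. A multilinear form on $V_1 \times \dots \times V_r$ which is invariant under the diagonal action of an open subgroup of $G$ is $G'$-invariant in each variable separately. It is zero if one of the $V_i$ is irreducible of infinite dimension.
\end{coro}

\begin{proof}
Apply Theorem \ref{theo:adm} (i) to the diagonal subgroup of $G^r$ and to the external tensor product of the $V_i$. The group $G/G'$ is commutative, so an irreducible admissible $V_i$ of infinite dimension satisfies $V_i(G')=V_i$.
\end{proof}

\subsubsection*{Arbitrary subgroups}

For general $H$, our result in characteristic $0$ requires a hypothesis on the reduction.

\begin{prop}
Let $\Pi$ be an admissible unitary $E$-Banach representation of $G$. Suppose that $J_\h(\pi)=0$ for every irreducible subquotient $\pi$ of $V=k \otimes_{\mathcal{O}_E} \Pi^0$. This is the case if $\h$ is not central and all these subquotients are supersingular. Then there is no non-zero continuous equivariant map from $\Pi$ to a finite-dimensional continuous representation of an open subgroup of $H$.
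\end{prop}

\begin{proof}
Let $H_1$ be any open subgroup of $H$. Let $V' \subset V$ be the sum of the $G$-subrepresentations with zero $H_1$-coinvariants, so that $V'_{H_1}=0$. If $V' \neq V$, then $V/V'$ has an irreducible subrepresentation. Its coinvariants vanish by Theorem \ref{theo:irr}, so those of its preimage in $V$ vanish too. This contradicts the definition of $V'$. Hence $V_{H_1}=0$.

A non-zero map $\lambda$ as in the statement can be scaled so that $\lambda(\Pi^0)$ lies in a lattice stable under a compact open subgroup of $H$, and so that $\lambda$ is non-zero modulo $\varpi_E$. Its reduction is invariant under some open subgroup $H_1$, which contradicts $V_{H_1}=0$.
\end{proof}

\appendix

\section{The exponential} \label{app:exp}

Fix a closed embedding $\mathbf{G} \subset \mathbf{GL}_d$. Let $\g_\flat$ be the set of $X \in \g$ whose eigenvalues have absolute value at most $|p|^2$. This is a condition on the characteristic polynomial. So $\g_\flat$ is open and closed, it is stable under $\Ad(G)$ and under multiplication by $\OF$, and it contains all nilpotent elements.

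On a bounded subset of $\g_\flat$, the Cayley--Hamilton theorem gives a uniform bound $\|X^m\| \leq C|p|^{2m}$. The exponential series therefore converges locally uniformly, and it defines a continuous map on $\g_\flat$ which commutes with conjugation. Its values lie in $G$. Indeed, if $\phi$ is an equation of $\mathbf{G}$, then $a \mapsto \phi(\exp aX)$ is given by a power series converging on $\OF$ and vanishing near $0$, so it is zero.

Thus $L_X=\exp(\OF X)$ is a commutative pro-$p$ subgroup of $G$, and $gL_Xg^{-1}=L_{\Ad(g)X}$ for $g \in G$. If $\rr$ is an $F$-subalgebra of $\n$, then $\exp\rr$ is the group of $F$-points of a unipotent subgroup.

\end{document}
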